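\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Hm}{{\mathbb H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Blow-up for the Real Defocusing Wave Equation in High Dimensions with Application on the Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that global regularity fails for the real-valued, defocusing wave equation
\[
 \partial_t^2u-\Delta u=-u^p,\quad (x,t)\in\Rm^n\times\Rm .
\]
For every odd $p\geq3$, including $p=3$, and every sufficiently large $n$, we construct a nonzero, real analytic, discretely self-similar solution in a cone wider than the backward light cone. It follows that some smooth, compactly supported data blow up in finite time. As an application we obtain blow-up for the defocusing shifted wave equation on $\Hm^n$, and for the defocusing Klein-Gordon equations on $\Rm^n$ and $\Hm^n$.
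\end{abstract}

\section{Introduction}

\paragraph{Wave equation on Euclidean spaces:} Let $p\geq3$ be an odd integer. We study real-valued solutions of
\begin{equation}\label{CP}
 \left\{\begin{array}{l}\partial_t^2u-\Delta u=-u^p,\quad (x,t)\in\Rm^n\times\Rm;\\ u|_{t=0}=u_0;\\ \partial_tu|_{t=0}=u_1.\end{array}\right.
\end{equation}
Data in $C_c^\infty(\Rm^n)$ generate a unique smooth solution on a maximal interval $[0,T_+)$, and $T_+$ can be finite only if the solution becomes unbounded. The sign is defocusing, so every term of the conserved energy
\[
 E=\int_{\Rm^n}\left(\frac12|\nabla u|^2+\frac12|\partial_tu|^2+\frac{u^{p+1}}{p+1}\right)dx
\]
is nonnegative. The dilations $u\mapsto\mu^{2/(p-1)}u(\mu x,\mu t)$ preserve the equation and the $\dot H^{s_p}\times\dot H^{s_p-1}$ norm of the data, where $s_p=\frac n2-\frac2{p-1}$. In the energy-supercritical range $p>p_c=1+\frac4{n-2}$ we have $s_p>1$, and the energy gives no control at small scales. The global regularity problem asks whether $T_+=\infty$ nevertheless.

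\paragraph{Shifted wave equation on hyperbolic spaces:} With $\rho=(n-1)/2$, the counterpart of \eqref{CP} on $\Hm^n$ is
\begin{equation}\label{CPH}
 \partial_t^2u-(\Delta_{\Hm^n}+\rho^2)u=-u^p,\quad (x,t)\in\Hm^n\times\Rm .
\end{equation}
It also has a nonnegative conserved energy, and its linear waves disperse faster than Euclidean ones. The same question can be asked for it.

\paragraph{Previous results on Euclidean spaces:} Global regularity in dimension three was proved by J\"orgens \cite{jorgens} for $p<p_c$, and by Struwe \cite{struwe} and Grillakis \cite{grillakis} for $p=p_c$. See \cite{ss} for higher dimensions. For a range of supercritical exponents, solutions are known to be global and to scatter provided that their critical Sobolev norm stays bounded \cite{km,kv,bulut}.

Blow-up is known for several related defocusing models. Tao \cite{tao1} constructed discretely self-similar solutions of wave systems on $\Rm^3$ with specially designed potentials. Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} proved blow-up for supercritical Schr\"odinger equations, and a stable self-similar blow-up on the twelve-dimensional torus is given in \cite{openai}. The results closest to ours concern \emph{complex-valued} solutions of $\partial_t^2u-\Delta u=-|u|^{p-1}u$. Shao, Wei and Zhang \cite{swz} proved blow-up for odd $p\geq29$ if $n=4$ and for odd $p\geq17$ if $n\geq5$. Buckmaster and Chen \cite{bc} treated $n=4$, $p=7$. These two works use the modulus and the phase of $u$ to reduce the problem to the relativistic Euler equations. We are not aware of an earlier example of blow-up for a real-valued solution of \eqref{CP}, in any dimension and for any exponent.

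\paragraph{Previous results on hyperbolic spaces:} Dispersive and Strichartz estimates for the shifted equation were obtained in \cite{tataru,apv}. Shen and Staffilani \cite{shenstaff} proved a Morawetz inequality. They deduced global existence and scattering for large data in the defocusing case when $2\leq n\leq6$ and $1<p<p_c$, and they proved blow-up for negative energy in the focusing case. The energy-critical equation is studied in \cite{shen}.

\paragraph{Goal of this paper:} We give a negative answer to the global regularity problem for \eqref{CP} and \eqref{CPH} in high dimensions. The argument has four parts.
\begin{itemize}
 \item We look for a solution in a backward cone which repeats itself under a fixed dilation. This route to blow-up is also the one taken in \cite{tao1}. Our solution is a power series in a few homogeneous polynomials on $\Rm^n$, one of which is harmonic of large degree $g$.
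 \item We solve a model equation for this series when $g$ is large. The nonlinearity regenerates the harmonic mode at a scale about $p$ times smaller, and all other interactions are exponentially weaker. The defocusing sign makes the new wave opposite to the old one. This excludes a stationary profile in our ansatz, but it allows one which oscillates in $\log|t|$. Amplification of converging waves in high dimensions was used by Tao \cite{tao2}, in a different way, to construct singular solutions of systems.
 \item We find polynomials on which the Laplacian acts as a small perturbation of the model operator. They are obtained by composing the quadratic maps attached to Clifford systems \cite{fkm,bw}.
 \item We show that the singularity survives smooth changes of the coefficients, by a stable manifold argument of the kind used for focusing equations in \cite{gs}. The change of variables used in \cite{tataru,shenstaff} then carries it to $\Hm^n$.
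\end{itemize}

\paragraph{Main Results} For each odd $p\geq3$ there is an integer $n_0(p)$ such that the following statements hold for all $n\geq n_0(p)$. All data and solutions are real-valued.
\begin{itemize}
 \item[(I)] The equation $\partial_t^2u-\Delta u=-u^p$ has a real analytic solution $u_*\not\equiv0$ in the cone $\{t<0,\ |x|<2|t|\}$ such that, for some $\beta\in(0,1)$,
 \begin{equation}\label{dss}
  u_*(\beta x,\beta t)=-\beta^{-\frac2{p-1}}u_*(x,t).
 \end{equation}
 \item[(II)] There are data $u_0,u_1\in C_c^\infty(\Rm^n)$ for which the solution of \eqref{CP} blows up in finite time.
 \item[(III)] There are smooth, compactly supported data for which the solution of \eqref{CPH} blows up in finite time. The same is true for $\partial_t^2u-\Delta u+cu=-u^p$ on $\Rm^n$ or $\Hm^n$, with any constant $c\in\Rm$.
\end{itemize}
Statements (I) and (II) are Theorem \ref{main1}, and (III) is Theorem \ref{main2}.

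\begin{remark}
The dimension $n_0(p)$ given by the proof is extremely large, and we do not estimate it. The method says nothing about low dimensions, in particular about $n=3$. The solution $u_*$ is not radial.
\end{remark}

\begin{remark}
By dilation, the data in (II) can be given arbitrarily small energy. For $p=3$, statement (II) shows that the a priori bound on the critical norm assumed in \cite{bulut} cannot be dropped in high dimensions.
\end{remark}

\paragraph{Structure of this paper:} Section 2 introduces the power series and the equation for the profile. Section 3 treats the linear part of this equation, and Section 4 solves it. In Section 5 we realize the profile on $\Rm^n$ and prove (I) and (II). Section 6 contains the proof of (III).

\section{Preliminary Results}

We fix $p=2q+1$ and $\alpha=2/(p-1)$. The large parameter is $g=2^L$, where $L\geq2$ is an integer. A second parameter $\omega$ ranges over
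\[
 J=\left[\frac{\pi}{2\log p},\frac{3\pi}{2\log p}\right].
\]
In Sections 2--4 the symbols $O(\cdot)$ and $o(\cdot)$ refer to $g\to\infty$. They may depend on $p$ and are uniform in all other parameters. We write $(\lambda)_k=\lambda(\lambda+1)\cdots(\lambda+k-1)$, with $(\lambda)_0=1$.

\subsection{Power Series}

\paragraph{Monomials:} We use independent variables $s,z,\bar z,\sigma_1,\dots,\sigma_{L-1}$, with degrees
\[
 \deg s=2,\qquad \deg z=\deg\bar z=g,\qquad \deg\sigma_l=2^{l+1}.
\]
A monomial has the form $m=s^kz^a\bar z^b\sigma^\gamma$. Its degree is $2k+g(a+b)+d_\gamma$, where $d_\gamma=\deg\sigma^\gamma$, and its \emph{charge} is $a-b$. The coefficient of $m$ in a series $U$ is denoted by $[m]U$. The conjugate $\bar U$ is obtained by conjugating the coefficients and exchanging $z$ and $\bar z$. We call $U$ \emph{real} if $\bar U=U$.

\begin{definition}
Let
\[
 \kappa=\frac p{2(p+1)^2},\qquad s_*=\frac\kappa g,\qquad z_*=(g\,s_*^g)^{1/2},
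\]
and define
\[
 \Big\|\sum c_{kab\gamma}\,s^kz^a\bar z^b\sigma^\gamma\Big\|=\sum|c_{kab\gamma}|\,s_*^kz_*^{a+b}.
\]
Let $X$ be the Banach space of series with finite norm which contain only monomials with $a+b$ odd. Let $X_p\subset X$ be the subspace in which also $a+b\geq p$.
\end{definition}

We have $\|UV\|\leq\|U\|\|V\|$, and a product of $p$ elements of $X$ lies in $X_p$. Each element of $X$ is holomorphic in the polydisc
\[
 \mathbb P=\{|s|<s_*,\ |z|<z_*,\ |\bar z|<z_*,\ |\sigma_l|<1\}.
\]
Since the norm is of $\ell^1$ type, operator norms can be computed on monomials.

\paragraph{Levels:} The \emph{level} of a monomial in $X$ is
\[
 j=k+\frac g2(a+b-1),\qquad\hbox{so that}\quad \deg m=g+2j+d_\gamma .
\]
The only monomials of level $j<g$ are $s^jz\sigma^\gamma$ and $s^j\bar z\sigma^\gamma$. The monomials in $X_p$ have level at least $qg$. Let $\Pi$ be the projection which keeps the monomials of level at most $g/2$. We split it as $\Pi=\Pi_0+\Pi_1$, where $\Pi_0$ keeps those with $\gamma=0$.

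\subsection{The Profile Equation}

For $m=s^kz^a\bar z^b\sigma^\gamma$ we set
\[
 \Lambda m=\big(\alpha+\deg m+\ii\omega(a-b)\big)m,\qquad B=\Lambda(\Lambda+1).
\]
The operator $B$ will represent $\partial_t^2$. Our model for the Laplacian is
\[
 \DD=\partial_s+g\,s^{g-1}\partial_z\partial_{\bar z}.
\]
It lowers the level by one and preserves the charge and $\gamma$. Both $B$ and $\DD$ commute with conjugation.

\begin{definition}\label{admissible}
A differential operator $\RR$ with polynomial coefficients is an {\bf admissible perturbation} if it lowers the degree by two, preserves the charge, commutes with conjugation, and satisfies
\[
 \|\RR m\|\leq e^{-g^2}(\deg m)^2\|m\|
\]
for every monomial $m$.
\end{definition}

The equation we shall solve, coefficient by coefficient, is
\begin{equation}\label{profile}
 BU-(\DD+\RR)U=-U^p .
\end{equation}

\subsection{Estimates on the Coefficients}

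Put
\[
 \lambda_0=\alpha+g,\qquad \lambda=\lambda_0+\ii\omega,\qquad F_j=\frac{(\lambda_0)_{2j}}{j!}\,s_*^j,
\]
and
\[
 h(\xi)=\frac{\xi}{\kappa(1+2\xi)^2},\qquad \Phi(\xi)=-\int_0^\xi\log h(\xi')\,d\xi'.
\]
By the choice of $\kappa$, the two roots of $h(\xi)=1$ are
\[
 \xi_-=\frac1{2p},\qquad \xi_+=\frac p2,
\]
and $h>1$ exactly between them. Thus $\Phi$ increases on $[0,\xi_-]$, decreases on $[\xi_-,\xi_+]$ and increases on $[\xi_+,\infty)$. As $\xi_-<1/2<\xi_+$, the constants
\[
 I=\Phi(\xi_-)-\Phi(\xi_+),\qquad \eta=\Phi(\xi_-)-\Phi(1/2)
\]
satisfy $0<\eta<I$. They depend on $p$ only.

\begin{lemma}\label{coefficients}
The following estimates hold.
\begin{itemize}
 \item[(a)] For all $j\geq1$ we have $F_{j-1}/F_j=h(j/g)(1+O(1/g))$. For $0\leq j\leq pg$ we have $F_j=\exp\big(g\Phi(j/g)+o(g)\big)$.
 \item[(b)] For all integers $k,d\geq0$ we have
 \[
  |(\lambda+d)_k|=(\lambda_0+d)_k\,(1+O(1/g)),\qquad (\lambda)_k=(\lambda_0)_k\,(1+k/g)^{\ii\omega}(1+O(1/g)).
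 \]
\end{itemize}
\end{lemma}
\begin{proof}
The first part of (a) follows from
\begin{equation}\label{ratio}
 \frac{F_{j-1}}{F_j}=\frac{j}{s_*(\lambda_0+2j-2)(\lambda_0+2j-1)}.
\end{equation}
Summing the logarithms gives a Riemann sum for $\Phi$. The function $\log h(\xi)-\log\xi$ is smooth on $[0,p]$, and Stirling's formula handles the term $\log\xi$. This proves the second part. For (b) we use
\[
 \log\frac{(\lambda+d)_k}{(\lambda_0+d)_k}=\sum_{\nu=0}^{k-1}\log\left(1+\frac{\ii\omega}{\lambda_0+d+\nu}\right)=\ii\omega\sum_{\nu=0}^{k-1}\frac1{\lambda_0+d+\nu}+O(1/g).
\]
When $d=0$, the last sum equals $\log(1+k/g)+O(1/g)$.
\end{proof}

\section{Linear Theory}

In this section we invert $B-\DD$. The inverse is exponentially large in $g$, but its leading part has a very simple range.

\subsection{Bounds for the Inverse}

\begin{proposition}\label{inverse}
Let $g$ be large and $T=B^{-1}\DD$. Then $T$ is bounded on $X$ and $1-T$ has a bounded inverse $S$. If $\RR$ is admissible, the operators
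\[
 G=SB^{-1},\qquad H=SB^{-1}\RR
\]
commute with conjugation, are norm continuous in $\omega\in J$, and satisfy
\begin{equation}\label{Gbounds}
 \|G\|\leq e^{Ig+o(g)},\qquad \|(1-\Pi)G\|\leq e^{(I-\eta)g+o(g)},\qquad \|H\|\leq e^{-g^2+O(g)}.
\end{equation}
\end{proposition}
\begin{proof}
Let $m=s^kz^a\bar z^b\sigma^\gamma\in X$ have level $j$, and put $\nu=a+b$. If $j=0$ then $Tm=0$. Assume $j\geq1$. The choice of $z_*$ gives
\[
 \|\DD m\|=\frac{k+ab}{s_*}\,\|m\|.
\]
On level $j-1$ the eigenvalues of $B$ have modulus at least $(\lambda_0+2j-2)(\lambda_0+2j-1)$. There are two cases.
\begin{itemize}
 \item Suppose $\nu<2g$. Since $\nu$ is odd, $ab\leq(\nu^2-1)/4\leq g(\nu-1)/2$. Hence $k+ab\leq j$, and \eqref{ratio} gives $\|Tm\|\leq(F_{j-1}/F_j)\|m\|$.
 \item Suppose $\nu>2g$. Then $g+2j\geq g\nu>2g^2$, so that
 \[
  k+ab\leq\frac{g+2j}2+\frac{\nu^2}4\leq\frac{(g+2j)^2}{2g^2}.
 \]
 Therefore $\|Tm\|\leq(\kappa g)^{-1}\|m\|\leq\frac12\|m\|$.
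\end{itemize}
Thus $T$ maps level $j$ to level $j-1$ with norm at most $\theta_j=\max\{F_{j-1}/F_j,\,1/2\}$. These numbers are bounded by Lemma \ref{coefficients}.

We define $Sm=m+Tm+\cdots+T^jm$. Its component of level $j'$ has norm at most $\theta_{j'+1}\cdots\theta_j\|m\|$. Fix an integer $C_0$ such that $h\leq1/4$ on $[C_0,\infty)$. Then $\theta_l=1/2$ for $l>C_0g$, so the components of level $j'\geq C_0g$ have total norm at most $2\|m\|$. There are at most $C_0g$ other components. For each of them, Lemma \ref{coefficients} gives
\[
 \theta_{j'+1}\cdots\theta_j\leq\exp\left(g\int_{j'/g}^\infty\max\{\log h,0\}\,d\xi+o(g)\right).
\]
The integral is at most $I$, and it is at most $I-\eta$ if $j'>g/2$. So $S$ extends to a bounded operator, which is the inverse of $1-T$, and
\[
 \|S\|\leq e^{Ig+o(g)},\qquad \|(1-\Pi)S\|\leq e^{(I-\eta)g+o(g)}.
\]
Every monomial in $X$ has degree at least $g\geq4$. Hence $\|B^{-1}\|\leq1$ and $\|B^{-1}\RR\|\leq4e^{-g^2}$, and \eqref{Gbounds} follows.

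Finally, $|a-b|\leq\deg m$, so the eigenvalue of $B^{-1}$ on $m$ has $\omega$-derivative $O((\deg m)^{-2})$. For fixed $g$, both $\|\DD m\|$ and $\|\RR m\|$ are bounded by a multiple of $(\deg m)^2\|m\|$. Thus $B^{-1}$, $T$ and $B^{-1}\RR$ are norm continuous in $\omega$, and so is $S=(1-T)^{-1}$. All these operators commute with conjugation.
\end{proof}

\subsection{The Low Levels}

We define the polynomials
\[
 \phi_\gamma=z\sigma^\gamma\sum_{j=0}^{g/2}\frac{(\lambda+d_\gamma)_{2j}}{j!}\,s^j,\qquad \phi=\phi_0 .
\]

\begin{lemma}\label{low}
If $N\in X_p$, then
\begin{equation}\label{range}
 \Pi GN=\sum_\gamma\Big(\big([z\sigma^\gamma]GN\big)\,\phi_\gamma+\big([\bar z\sigma^\gamma]GN\big)\,\bar\phi_\gamma\Big).
\end{equation}
Moreover, for integers $j,b\geq0$ and $k=j+bg$,
\begin{equation}\label{explicit}
 [z\sigma^\gamma]\,G\big(s^jz^{b+1}\bar z^b\sigma^\gamma\big)=\frac{(b+1)!\,k!}{(\lambda+d_\gamma)_{2k+2}}.
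\end{equation}
\end{lemma}
\begin{proof}
We have $(B-\DD)GN=N$, and $N$ has no terms of level less than $g$. Hence the coefficients $y_j=[s^jz\sigma^\gamma]GN$ satisfy
\[
 (\lambda+d_\gamma+2j)(\lambda+d_\gamma+2j+1)\,y_j=(j+1)\,y_{j+1},\qquad 0\leq j<g/2 .
\]
The coefficients of $s^j\bar z\sigma^\gamma$ satisfy the same relation with $\bar\lambda$. This gives \eqref{range}.

Next we claim that $\DD^k(s^jz^{b+1}\bar z^b)=(b+1)!\,k!\,z$. This is clear for $k=0$. For $k\geq1$ we apply $\DD$ once and use induction, which gives the coefficient
\[
 j\,(b+1)!\,(k-1)!+g(b+1)b\cdot b!\,(k-1)!=(b+1)!\,k!.
\]
The left side of \eqref{explicit} is the coefficient of $z\sigma^\gamma$ in $T^kB^{-1}(s^jz^{b+1}\bar z^b\sigma^\gamma)$. The $k+1$ factors $B^{-1}$ act on the levels $k,k-1,\dots,0$, always with charge one. Together they contribute $1/(\lambda+d_\gamma)_{2k+2}$.
\end{proof}

\section{A Solution of the Profile Equation}

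\begin{theorem}\label{existence}
Let $g=2^L$ be sufficiently large, depending only on $p$. For every admissible perturbation $\RR$ there exist $\omega\in J$ and a real series $U\in X$ which solves \eqref{profile} and satisfies $[z]U\neq0$.
\end{theorem}

Informally, we expect $U$ to be close to $A(\phi+\bar\phi)$ with $A>0$. Inserting this into $U=-G(U^p)$ and taking the coefficient of $z$ leads to
\[
 A=-c(\omega)A^p,\qquad\hbox{where}\quad c(\omega)=[z]\,G\big((\phi+\bar\phi)^p\big).
\]
We shall see that the argument of $c(\omega)$ is close to $-\omega\log p$. So this equation can be solved with $\omega$ near $\pi/\log p$. The proof is given in Subsection \ref{proofexistence}.

\subsection{Preliminary Results}

For $\mathbf j=(j_1,\dots,j_p)\in\{0,\dots,g/2\}^p$ we put $k=qg+j_1+\cdots+j_p$ and
\[
 w(\mathbf j)=\frac{k!}{(\lambda_0)_{2k+2}}\prod_{l=1}^p\frac{(\lambda_0)_{2j_l}}{j_l!}
 =\frac{s_*^{qg}\,F_{j_1}\cdots F_{j_p}}{(\lambda_0+2k)(\lambda_0+2k+1)\,F_k}.
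\]
We also define the positive number
\[
 c_0=\binom pq(q+1)!\sum_{\mathbf j}w(\mathbf j).
\]

\begin{lemma}\label{laplace}
We have
\[
 c(\omega)=c_0\big(p^{-\ii\omega}+o(1)\big),\qquad c_0=\|\phi\|^{p-1}e^{Ig+o(g)}.
\]
In addition, if $\psi$ ranges over a bounded, equicontinuous family of functions on $[0,1/2]^p$, then
\begin{equation}\label{concentration}
 \sum_{\mathbf j}w(\mathbf j)\,\psi(\mathbf j/g)=\big(\psi(\xi_-,\dots,\xi_-)+o(1)\big)\sum_{\mathbf j}w(\mathbf j).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{coefficients},
\[
 w(\mathbf j)=s_*^{qg}\exp\big(g\,\Theta(\mathbf j/g)+o(g)\big),\qquad
 \Theta(\xi_1,\dots,\xi_p)=\sum_l\Phi(\xi_l)-\Phi\Big(q+\sum_l\xi_l\Big).
\]
On $[0,1/2]$ the function $\Phi$ has a unique maximum point, $\xi_-$. On $[q,\infty)$ it has a unique minimum point, $\xi_+$. The two are compatible, because
\[
 q+p\,\xi_-=q+\frac12=\xi_+ .
\]
So $\Theta$ attains its maximum on $[0,1/2]^p$ only at $(\xi_-,\dots,\xi_-)$. The terms with $\mathbf j/g$ outside a fixed neighborhood of this point are exponentially smaller than the largest term, and there are $O(g^p)$ terms in all. This proves \eqref{concentration}. It also shows that
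\[
 c_0=s_*^{qg}\exp\big(g(p\Phi(\xi_-)-\Phi(\xi_+))+o(g)\big).
\]
Lemma \ref{coefficients} gives $\|\phi\|=z_*\exp(g\Phi(\xi_-)+o(g))$. Since $z_*^{p-1}=g^qs_*^{qg}$, the formula for $c_0$ follows.

The part of $(\phi+\bar\phi)^p$ with charge one is $\binom pq\phi^{q+1}\bar\phi^q$. By \eqref{explicit},
\[
 c(\omega)=\binom pq(q+1)!\sum_{\mathbf j}\frac{k!}{(\lambda)_{2k+2}}\prod_{l\leq q+1}\frac{(\lambda)_{2j_l}}{j_l!}\prod_{l>q+1}\frac{(\bar\lambda)_{2j_l}}{j_l!}.
\]
By Lemma \ref{coefficients}(b), the summand equals $w(\mathbf j)(1+O(1/g))$ times
\[
 (1+2k/g)^{-\ii\omega}\prod_{l\leq q+1}(1+2j_l/g)^{\ii\omega}\prod_{l>q+1}(1+2j_l/g)^{-\ii\omega}.
\]
At the maximum point this factor is $(1+p)^{-\ii\omega}(1+1/p)^{\ii\omega}=p^{-\ii\omega}$. Now apply \eqref{concentration}.
\end{proof}

For $r\in[1/2,2]$ and $\omega\in J$ we set
\[
 A=(r/c_0)^{1/(p-1)},\qquad V=A(\phi+\bar\phi).
\]
By Lemma \ref{laplace},
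\begin{equation}\label{sizeV}
 \|V\|^{p-1}=e^{-Ig+o(g)}.
\end{equation}
The next lemma controls the low-level terms which involve the variables $\sigma_l$.

\begin{lemma}\label{shifted}
Let $\KK W=\Pi_1G(pV^{p-1}W)$. For large $g$ the operator $1+\KK$ is invertible on $X$, and $\|(1+\KK)^{-1}\|\leq e^{o(g)}$.
\end{lemma}
\begin{proof}
By \eqref{Gbounds} and \eqref{sizeV} we have $\|\KK\|\leq e^{o(g)}$. By \eqref{range}, the range of $\KK$ lies in the closed span $Y$ of the $\phi_\gamma$ and $\bar\phi_\gamma$ with $\gamma\neq0$. It suffices to prove that $\KK$ has norm at most $3/4$ on $Y$. Indeed, we then have $\|\KK^j\|\leq(3/4)^{j-1}e^{o(g)}$ for $j\geq1$, and the Neumann series converges.

Fix $\gamma\neq0$. Since $G$ preserves $\gamma$ and the charge, $\KK\phi_\gamma=\mu_1\phi_\gamma+\mu_2\bar\phi_\gamma$, where
\begin{align*}
 \mu_1&=pA^{p-1}\binom{2q}q\,[z\sigma^\gamma]G\big(\phi^q\bar\phi^q\phi_\gamma\big),\\
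 \mu_2&=pA^{p-1}\binom{2q}{q-1}\,[\bar z\sigma^\gamma]G\big(\phi^{q-1}\bar\phi^{q+1}\phi_\gamma\big).
\end{align*}
We use \eqref{explicit}, its conjugate, Lemma \ref{coefficients}(b) and the identity $\binom{2q}q+\binom{2q}{q-1}=\binom pq$. They give
\[
 |\mu_1|+|\mu_2|\leq(1+o(1))\,pA^{p-1}\binom pq(q+1)!\sum_{\mathbf j}w(\mathbf j)\prod_{\nu=2j_p}^{2k+1}\frac{\lambda_0+\nu}{\lambda_0+d_\gamma+\nu}.
\]
The product decreases with $d_\gamma$, and $d_\gamma\geq2$. It is therefore at most
\[
 \frac{(\lambda_0+2j_p)(\lambda_0+2j_p+1)}{(\lambda_0+2k+2)(\lambda_0+2k+3)}=\left(\frac{1+2j_p/g}{1+2k/g}\right)^2(1+O(1/g)).
\]
At the maximum point of $\Theta$ the square equals $p^{-2}$. By \eqref{concentration} we obtain, uniformly in $\gamma$,
\[
 |\mu_1|+|\mu_2|\leq\frac rp+o(1)\leq\frac34 .
\]
The same bound holds for $\KK\bar\phi_\gamma$ by conjugation. No two of the polynomials $\phi_\gamma,\bar\phi_\gamma$ share a monomial, and $\|\phi_\gamma\|=\|\bar\phi_\gamma\|$. Hence the norm of $\KK$ on $Y$ is at most $3/4$.
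\end{proof}

\subsection{Proof of Theorem \ref{existence}}\label{proofexistence}

We look for $U=V+W$, with $W$ real, such that
\begin{align}
 W&=-(1-\Pi_0)G(U^p)+HU,\label{eqW}\\
 V&=-\Pi_0G(U^p).\label{eqV}
\end{align}
The sum of these equations is $U=SB^{-1}(\RR U-U^p)$. Applying $1-T$ and then $B$ gives \eqref{profile}.

\paragraph{The equation for $W$} Since $V$ does not involve $\sigma$, we have $\Pi_1G(V^p)=0$. So \eqref{eqW} is equivalent to $W=(1+\KK)^{-1}\mathcal N(W)$, where
\[
 \mathcal N(W)=-(1-\Pi)G(U^p)-\Pi_1G\big(U^p-V^p-pV^{p-1}W\big)+HU .
\]
Let $M$ be the maximum of $\|V\|$ over $(r,\omega)\in[1/2,2]\times J$. By \eqref{sizeV}, $M^{p-1}=e^{-Ig+o(g)}$ and $\|V\|=e^{o(g)}M$. Consider the set of real $W\in X$ with
\[
 \|W\|\leq e^{-\eta g/2}M .
\]
On this set, \eqref{Gbounds} gives
\[
 \|\mathcal N(W)\|\leq e^{(I-\eta)g+o(g)}M^p+e^{Ig+o(g)}M^{p-2}\|W\|^2+e^{-g^2+O(g)}M\leq e^{-\eta g+o(g)}M .
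\]
In the same way,
\[
 \|\mathcal N(W)-\mathcal N(W')\|\leq e^{-\eta g/2+o(g)}\|W-W'\| .
\]
All the operators involved preserve real series. By Lemma \ref{shifted}, $(1+\KK)^{-1}\mathcal N$ is a contraction of this set when $g$ is large, uniformly in $(r,\omega)$ and $\RR$. Its fixed point $W$ depends continuously on $(r,\omega)$, by Proposition \ref{inverse}.

\paragraph{The equation for $(r,\omega)$} By \eqref{range} and the reality of $U$,
\[
 \Pi_0G(U^p-V^p)=\eps\phi+\bar\eps\bar\phi
\]
for a complex number $\eps$ which is continuous in $(r,\omega)$. We have
\[
 2|\eps|\,\|\phi\|\leq\|G\|\,\|U^p-V^p\|\leq e^{-\eta g/2+o(g)}M,\qquad 2A\|\phi\|=e^{o(g)}M .
\]
Thus $\eps/A=o(1)$. Equation \eqref{eqV} is the single complex equation $A+c(\omega)A^p+\eps=0$. After division by $A$, Lemma \ref{laplace} turns it into
\[
 1+r\,p^{-\ii\omega}+o(1)=0,
\]
where the error is continuous and uniformly small on the rectangle $[1/2,2]\times J$. The map $(r,\omega)\mapsto1+rp^{-\ii\omega}$ is injective on this rectangle and vanishes at the interior point $(1,\pi/\log p)$. Its restriction to the boundary therefore winds once around the origin. For large $g$ the perturbed map has the same winding number, so it has a zero. This solves \eqref{eqV}.

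\paragraph{The leading coefficient} By \eqref{eqW}, $[z]W=[z]HU$. Since $M=e^{O(g)}Az_*$, we obtain $|[z]W|\leq e^{-g^2+O(g)}A$. Hence $[z]U=A+[z]W\neq0$. \qed

\section{Blow-up Results in the Euclidean Spaces}

\begin{theorem}\label{main1}
For every odd $p\geq3$ there exist $n_0$ and $\beta\in(0,1)$ such that the following holds for all $n\geq n_0$. The equation $\partial_t^2u-\Delta u=-u^p$ has a real-valued, real analytic solution $u_*\not\equiv0$ in
\[
 \{(x,t)\in\Rm^n\times\Rm:\ t<0,\ |x|<2|t|\}
\]
which satisfies \eqref{dss}. In addition, there are real data $u_0,u_1\in C_c^\infty(\Rm^n)$ for which the solution of \eqref{CP} has $T_+\leq1$.
\end{theorem}

In this section $g=2^L$ is fixed so that Theorem \ref{existence} applies. We have to realize the variables $s,z,\bar z,\sigma_l$ as polynomials on a Euclidean space.

\subsection{Quadratic Maps}

The following construction is classical \cite{fkm,bw}.

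\begin{lemma}\label{clifford}
Let $k\geq2$ and let $N$ be a multiple of $2^k$. There is a homogeneous quadratic map $Q:\Rm^N\to\Rm^k$ such that
\[
 \Delta Q_a=0,\qquad \nabla Q_a\cdot\nabla Q_b=4|x|^2\delta_{ab},\qquad |Q(x)|\leq|x|^2 .
\]
\end{lemma}
\begin{proof}
For $1\leq a\leq k$ consider the $N\times N$ matrices
\[
 P_a=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(a-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\mathrm{Id}_{N/2^a}.
\]
They are symmetric, have trace zero and satisfy $P_aP_b+P_bP_a=2\delta_{ab}$. Thus $P_ax\cdot P_bx=|x|^2\delta_{ab}$. We take $Q_a(x)=P_ax\cdot x$. The two identities follow by differentiation, and the last bound is Bessel's inequality.
\end{proof}

\subsection{Translation Between Two Equations}

\begin{proposition}\label{realization}
There exist an integer $n_0$, an admissible perturbation $\RR$, and homogeneous polynomials $s,\sigma_1,\dots,\sigma_{L-1}$ (real) and $z$ (complex) on $\Rm^{n_0}$, of the degrees assigned in Section 2, with the following properties. Here $\Psi=(s,z,\bar z,\sigma)$, and $\bar z$ is the complex conjugate of $z$.
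\begin{itemize}
 \item[(a)] $\Psi$ maps the ball $\{|x|\leq2\}$ into $\mathbb P$.
 \item[(b)] $\Delta(f\circ\Psi)=\big((\DD+\RR)f\big)\circ\Psi$ for every polynomial $f$.
 \item[(c)] $\mathrm{Re}(cz)\not\equiv0$ for every complex number $c\neq0$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $N$ be a large integer, to be chosen last. Put $n_L=2$ and $n_l=N2^{n_{l+1}}$ for $0\leq l<L$. Let $Q^l:\Rm^{n_l}\to\Rm^{n_{l+1}}$ be given by Lemma \ref{clifford}. For $x\in\Rm^{n_0}$ we define
\[
 y_0=x,\qquad y_{l+1}=Q^l(y_l),\qquad \mu_l=4^l|y_0|^2\cdots|y_{l-1}|^2,
\]
with empty products equal to one. The map $y_l$ is homogeneous of degree $2^l$. By the chain rule and induction on $l$,
\begin{equation}\label{morphism}
 \Delta(f\circ y_l)=\mu_l\,(\Delta f)\circ y_l,\qquad \nabla(f\circ y_l)\cdot\nabla(f'\circ y_l)=\mu_l\,(\nabla f\cdot\nabla f')\circ y_l
\end{equation}
for all polynomials $f,f'$ on $\Rm^{n_l}$. In particular $\Delta|y_l|^2=2n_l\mu_l$. By induction, none of the $y_l$ or $\mu_l$ vanishes identically.

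\smallskip\noindent\textit{Normalization.} For $0\leq l\leq L$ define recursively $a_l=2^{l+1}n_l\,a_0\cdots a_{l-1}$. We set
\[
 \varrho_l=\frac{|y_l|^2}{a_l}\quad(l<L),\qquad z=\frac{y_L^1+\ii y_L^2}{\sqrt{a_L}},\qquad m_l=2^l\varrho_0\cdots\varrho_{l-1}\quad(l\leq L).
\]
Then $m_l=2n_l\mu_l/a_l$, and \eqref{morphism} gives
\[
 \Delta\varrho_l=m_l,\qquad \Delta z=0,\qquad \nabla z\cdot\nabla z=0,\qquad 2\nabla z\cdot\nabla\bar z=m_L .
\]
It follows that $|\nabla\,\mathrm{Re}(cz)|^2=|c|^2m_L/4$, which proves (c).

Let $l<L$, and let $v$ be one of $\varrho_l,\dots,\varrho_{L-1},z,\bar z$. Then $v$ is a homogeneous polynomial in $y_l$ of degree $2^{-l}\deg v$. By \eqref{morphism} and Euler's identity,
\[
 \nabla\varrho_l\cdot\nabla v=\frac{2^{-l}\deg v}{n_l}\,m_l\,v .
\]
We have now computed every coefficient in the chain rule. On functions of $(\varrho_0,\dots,\varrho_{L-1},z,\bar z)$ the Laplacian acts as
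\begin{equation}\label{chain}
 \sum_{l<L}m_l\,\partial_{\varrho_l}+m_L\,\partial_z\partial_{\bar z}+\sum_{l<L}\frac1{n_l}\RR_l .
\end{equation}
Each $\RR_l$ is a second order operator with polynomial coefficients which does not depend on $N$. It lowers the degree by two, preserves the charge and commutes with conjugation.

\smallskip\noindent\textit{Change of variables.} We now straighten the vector field in \eqref{chain}. Let $\delta>0$ and $s=\varrho_0$. Suppose that $\varrho_0,\dots,\varrho_{l-1}$, and hence $m_l$, have been written as polynomials in $s,\sigma_1,\dots,\sigma_{l-1}$. We define $\sigma_l$ by
\[
 \varrho_l=\delta\sigma_l+\int_0^sm_l(s',\sigma_1,\dots,\sigma_{l-1})\,ds',\qquad 1\leq l<L .
\]
This is a triangular change of variables. It is polynomial in both directions, has real coefficients, respects the degrees and does not depend on $N$. In the new variables $\partial_s\varrho_l=m_l$, so the first sum in \eqref{chain} equals $\partial_s$. By induction, $\varrho_l=s^{2^l}+O(\delta)$ and $m_l=2^ls^{2^l-1}+O(\delta)$ as $\delta\to0$, in the sense of coefficients. Hence \eqref{chain} equals $\DD+\RR$, where
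\[
 \RR=(m_L-g\,s^{g-1})\,\partial_z\partial_{\bar z}+\sum_{l<L}\frac1{n_l}\RR_l .
\]
This gives (b).

\smallskip\noindent\textit{Choice of $\delta$ and $N$.} The operators of order at most two with polynomial coefficients which lower the degree by two form a finite-dimensional space. Each of them satisfies $\|\RR m\|\leq C(\deg m)^2\|m\|$, with a constant $C$ that tends to zero with its coefficients. We first choose $\delta$ small and then $N$ large, so that $\RR$ is admissible.

Finally, if $|x|\leq2$ then $|y_l|\leq2^{2^l}$, while $a_l\geq N$. So $\varrho_l$ and $z$ tend to zero uniformly on this ball as $N\to\infty$. The $\sigma_l$ are fixed polynomials in $\varrho_0,\dots,\varrho_l$ without constant term, so they tend to zero as well. Enlarging $N$ if necessary, we obtain (a).
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Take $n_0$, $\Psi$ and $\RR$ from Proposition \ref{realization}. Let $\omega$ and $U=\sum c_mm$ be given by Theorem \ref{existence} for this $\RR$, and let $\lambda_m$ be the eigenvalue of $\Lambda$ on $m$. For $t<0$ and $y=x/|t|$ with $|y|<2$, we define
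\[
 u_*(x,t)=|t|^{-\alpha}\,U\big(s(y),\,|t|^{-\ii\omega}z(y),\,|t|^{\ii\omega}\bar z(y),\,\sigma(y)\big)=\sum_mc_m|t|^{-\lambda_m}\,m(\Psi(x)).
\]
The argument of $U$ lies in $\mathbb P$. So $u_*$ is real analytic, and the series may be differentiated term by term. It is real-valued because $\bar U=U$.

For a series $f$ we write $u[f]$ for the function defined by the same formula. Then
\[
 \partial_t^2u[U]=t^{-2}u[BU],\qquad \Delta u[U]=t^{-2}u[(\DD+\RR)U],\qquad u[U]^p=t^{-2}u[U^p].
\]
The second identity holds because $\DD+\RR$ lowers the degree by two and preserves the charge. The third holds because $p\alpha=\alpha+2$. Thus \eqref{profile} says that $\partial_t^2u_*-\Delta u_*=-u_*^p$.

Every monomial of $U$ has odd charge, so \eqref{dss} holds with $\beta=e^{-\pi/\omega}$. With $c=[z]U\neq0$ we have
\[
 u_*(x,-1)=2\,\mathrm{Re}(cz(x))+O(|x|^{g+2})\quad\hbox{as } x\to0 .
\]
By Proposition \ref{realization}(c), $u_*$ does not vanish identically in the light cone $|x|<|t|$. If $n>n_0$, we let $u_*$ be independent of the remaining coordinates.

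Now choose $u_0,u_1\in C_c^\infty(\Rm^n)$ which agree with $u_*(\cdot,-1)$ and $\partial_tu_*(\cdot,-1)$ on the closed unit ball. Suppose that the solution $u$ of \eqref{CP} has $T_+>1$. By finite speed of propagation, $u_*(x,t)=u(x,t+1)$ for $-1\leq t<0$ and $|x|\leq|t|$. So $u_*$ is bounded in this region. But if $u_*(x,t)\neq0$ at a point of the region, then $|u_*(\beta^jx,\beta^jt)|\to\infty$ by \eqref{dss}. This contradiction finishes the proof. \qed

\section{An Application on the Shifted Wave Equation on $\Hm^n$}

\begin{theorem}\label{main2}
Let $p$ and $n$ be as in Theorem \ref{main1}, let $c\in\Rm$, and let $\mathbb M$ be $\Rm^n$ or $\Hm^n$. There are real data in $C_c^\infty(\mathbb M)$ for which the smooth solution of
\begin{equation}\label{KG}
 \partial_t^2u-\Delta_{\mathbb M}u+cu=-u^p
\end{equation}
blows up in finite time.
\end{theorem}

The choice $\mathbb M=\Hm^n$, $c=-\rho^2$ gives \eqref{CPH}. These equations have no dilation symmetry, so we construct solutions which approach $u_*$ at small scales.

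\subsection{Equations with Variable Coefficients}

\begin{proposition}\label{variable}
Let $K_0,K_1$ be smooth real functions near the origin of $\Rm^n\times\Rm$, with $K_1(0,0)=1$. For small $\eps>0$ the equation
\begin{equation}\label{varK}
 \partial_t^2u-\Delta u+K_0u=-K_1u^p
\end{equation}
has a smooth, real solution in $\{-\eps\leq t<0,\ |x|\leq|t|\}$ which is unbounded near the origin.
\end{proposition}
\begin{proof}
The function $\eps^\alpha u(\eps x,\eps t)$ solves \eqref{varK} with the coefficients
\[
 K_0^\eps=\eps^2K_0(\eps x,\eps t),\qquad K_1^\eps=K_1(\eps x,\eps t).
\]
Put $b=\beta^2$, so that $b^\alpha u_*(bx,bt)=u_*(x,t)$. Let $\Gamma=\{-1\leq t\leq-b,\ |x|\leq|t|\}$. Fix an integer $k>n/2+1$, and let $\mathcal H=H^k(B_1)\times H^{k-1}(B_1)$, where $B_1$ is the unit ball.

\smallskip\noindent\textit{The period map.} Let $\chi$ be a smooth function on $\Rm^n\times[-1,-b]$ which equals one on $\Gamma$ and is supported in $|x|\leq\frac32|t|$. We extend $v\in\mathcal H$ to $\Rm^n$ by a linear extension operator that is bounded on all Sobolev spaces of nonnegative integer order. With these data at $t=-1$ we solve
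\[
 \partial_t^2w-\Delta w=-\chi\,\big(K_1^\eps(u_*+w)^p-u_*^p+K_0^\eps(u_*+w)\big).
\]
The right side is a polynomial in $w$ whose coefficients are smooth, compactly supported and smooth in $\eps$. It vanishes when $w=0$ and $\eps=0$. Recall that $H^k(\Rm^n)$ is an algebra. By the energy inequality and the implicit function theorem, for small $(v,\eps)$ there is a solution in $C([-1,-b];H^k\times H^{k-1})$ which depends smoothly on $(v,\eps)$. It is smooth if $v$ is smooth on $\overline{B_1}$. In $\Gamma$, the function $u_*+w$ solves \eqref{varK} with coefficients $K_0^\eps,K_1^\eps$. We define
\[
 \mathcal T(v,\eps)=\big(b^\alpha w(b\,\cdot,-b),\ b^{\alpha+1}\partial_tw(b\,\cdot,-b)\big)\big|_{B_1}\in\mathcal H .
\]
Then $\mathcal T(0,0)=0$. Let $\MM$ be the derivative of $\mathcal T$ in $v$ at $(0,0)$.

\smallskip\noindent\textit{The spectrum of $\MM$.} Let $\MM_0$ be the corresponding map for the free wave equation. The difference $\MM-\MM_0$ is a Duhamel term which gains one derivative, so it is compact. For $v=(v^0,v^1)$ consider the seminorm
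\[
 |v|^2=\sum_{|\nu|=k-1}\Big(\|\nabla\partial^\nu v^0\|_{L^2(B_1)}^2+\|\partial^\nu v^1\|_{L^2(B_1)}^2\Big).
\]
The energy inequality in the cone gives $|\MM_0v|\leq b^{\alpha+k-n/2}|v|$. The kernel of the seminorm is a finite-dimensional space of polynomials, and on the quotient the seminorm is equivalent to the quotient norm. Hence the essential spectral radius of $\MM_0$, and that of $\MM$, is at most $b^{\alpha+k-n/2}<b$.

We can therefore choose $\mu\in(b,1)$ such that the spectrum of $\MM$ avoids the circle of radius $\mu$. Let $P_-$ and $P_+$ be the spectral projections for the inside and the outside of this circle. The range of $P_+$ is finite-dimensional, and $\MM$ is invertible on it. By density, $P_-\mathcal H$ has a complement $Y$ consisting of functions that are smooth on $\overline{B_1}$.

\smallskip\noindent\textit{A decaying orbit.} We work with sequences in $\mathcal H$ normed by $\sup_{j\geq0}\mu^{-j}\|v_j\|$. Given such a sequence $(f_j)$, the formula
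\[
 v_j=\MM^j\tilde v+\sum_{l<j}\MM^{j-1-l}P_-f_l-\sum_{l\geq j}\MM^{j-1-l}P_+f_l
\]
solves $v_{j+1}=\MM v_j+f_j$. There is a unique $\tilde v\in P_-\mathcal H$ for which $v_0\in Y$. With this choice, $(f_j)\mapsto(v_j)$ is a bounded linear map. We apply it to
\[
 f_j=\mathcal T(v_j,\eps b^j)-\MM v_j .
\]
This expression is $O(\|v_j\|^2+\eps b^j)$, and its derivative in $v_j$ is $O(\|v_j\|+\eps)$. Since $b<\mu<1$, the contraction principle gives, for small $\eps$, a sequence with
\[
 v_{j+1}=\mathcal T(v_j,\eps b^j),\qquad v_0\in Y,\qquad \|v_j\|\leq C\eps\mu^j .
\]

Let $w_j$ be the solution associated with $(v_j,\eps b^j)$. All $v_j$ and $w_j$ are smooth, because $v_0$ is. We define $u$ by
\[
 (\eps b^j)^\alpha\,u(\eps b^jx,\eps b^jt)=(u_*+w_j)(x,t),\qquad (x,t)\in\Gamma,\quad j\geq0 .
\]
The Cauchy data of consecutive pieces agree, so $u$ is a smooth solution of \eqref{varK} in the stated cone. By Sobolev embedding $w_j\to0$ uniformly on $\Gamma$, while $u_*\not\equiv0$ there. Hence $u$ is unbounded near the origin.
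\end{proof}

\subsection{Proof of Theorem \ref{main2}}

If $\mathbb M=\Rm^n$, we take $K_0=c$ and $K_1=1$ in Proposition \ref{variable}. We then extend the data at $t=-\eps$ to smooth, compactly supported functions and conclude as in the proof of Theorem \ref{main1}.

Let $\mathbb M=\Hm^n$, with polar coordinates $(r,\Theta)$. Following \cite{tataru,shenstaff}, we use in the cone $1+t>|x|$ the coordinates
\[
 x=\Theta\,e^\tau\sinh r,\qquad 1+t=e^\tau\cosh r,
\]
and we put $v=e^{\rho\tau}u$. In these coordinates $\partial_t^2-\Delta=e^{-2\tau}(\partial_\tau^2+2\rho\,\partial_\tau-\Delta_{\Hm^n})$, so
\[
 (\partial_\tau^2-\Delta_{\Hm^n}-\rho^2)\,v=e^{(\rho+2)\tau}(\partial_t^2-\Delta)\,u .
\]
Thus $v$ solves \eqref{KG}, with $\tau$ as time, exactly when $u$ solves \eqref{varK} with
\[
 K_0=(c+\rho^2)e^{-2\tau},\qquad K_1=e^{((p-1)\rho-2)\tau},\qquad e^{2\tau}=(1+t)^2-|x|^2 .
\]
These functions are smooth near the origin, and $K_1(0,0)=1$. Let $u$ be given by Proposition \ref{variable}.

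The condition $|x|\leq-t$ is equivalent to $r\leq-\tau$, and $\tau\geq-\eps$ implies $t\geq-\eps$. So $v$ is a smooth solution of \eqref{KG} in the cone $\{-\eps\leq\tau<0,\ r\leq|\tau|\}$, and it is unbounded near the vertex. We extend its Cauchy data at $\tau=-\eps$ from the closed geodesic ball of radius $\eps$ to functions in $C_c^\infty(\Hm^n)$. By finite speed of propagation, the smooth solution with these data agrees with $v$ in the cone for as long as it exists. Its lifespan is therefore at most $\eps$. \qed

\begin{thebibliography}{99}
\bibitem{apv} J.-P. Anker, V. Pierfelice and M. Vallarino, The wave equation on hyperbolic spaces, \textit{J. Differential Equations} 252 (2012).
\bibitem{bw} P. Baird and J. C. Wood, \textit{Harmonic Morphisms Between Riemannian Manifolds}, Oxford University Press, 2003.
\bibitem{bc} T. Buckmaster and J. Chen, Blowup for the defocusing septic complex-valued nonlinear wave equation in $\Rm^{4+1}$, preprint, 2024.
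\bibitem{bulut} A. Bulut, Global well-posedness and scattering for the defocusing energy-supercritical cubic nonlinear wave equation, \textit{J. Funct. Anal.} 263 (2012).
\bibitem{fkm} D. Ferus, H. Karcher and H.-F. M\"unzner, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, \textit{Math. Z.} 177 (1981).
\bibitem{gs} I. Glogi\'c and B. Sch\"orkhuber, Co-dimension one stable blowup for the supercritical cubic wave equation, \textit{Adv. Math.} 390 (2021).
\bibitem{grillakis} M. Grillakis, Regularity and asymptotic behavior of the wave equation with a critical nonlinearity, \textit{Ann. of Math.} 132 (1990).
\bibitem{jorgens} K. J\"orgens, Das Anfangswertproblem im Gro{\ss}en f\"ur eine Klasse nichtlinearer Wellengleichungen, \textit{Math. Z.} 77 (1961).
\bibitem{km} C. Kenig and F. Merle, Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications, \textit{Amer. J. Math.} 133 (2011).
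\bibitem{kv} R. Killip and M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, \textit{Trans. Amer. Math. Soc.} 363 (2011).
\bibitem{mrrs} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \textit{Invent. Math.} 227 (2022).
\bibitem{openai} OpenAI, Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus, preprint, 2026, github.com/openai/math.
\bibitem{swz} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear wave equation, \textit{Forum Math. Pi} 13 (2025).
\bibitem{ss} J. Shatah and M. Struwe, Regularity results for nonlinear wave equations, \textit{Ann. of Math.} 138 (1993).
\bibitem{shen} R. Shen, Energy-critical semi-linear shifted wave equation on the hyperbolic spaces, arXiv:1408.0331.
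\bibitem{shenstaff} R. Shen and G. Staffilani, A semi-linear shifted wave equation on the hyperbolic spaces with application on a quintic wave equation on $\Rm^2$, arXiv:1402.3879.
\bibitem{struwe} M. Struwe, Globally regular solutions to the $u^5$ Klein-Gordon equation, \textit{Ann. Scuola Norm. Sup. Pisa} 15 (1988).
\bibitem{tao1} T. Tao, Finite-time blowup for a supercritical defocusing nonlinear wave system, \textit{Anal. PDE} 9 (2016).
\bibitem{tao2} T. Tao, Finite time blowup for high dimensional nonlinear wave systems with bounded smooth nonlinearity, \textit{Comm. Partial Differential Equations} 41 (2016).
\bibitem{tataru} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation, \textit{Trans. Amer. Math. Soc.} 353 (2001).
\end{thebibliography}

\end{document}
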